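\documentclass[oneside,a4paper,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\bF}{\mathbb F}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bB}{\mathbf B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
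\DeclareMathOperator{\AH}{AH}
\DeclareMathOperator{\len}{length}

\title{Finite length and toric invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be any prime and let $G$ be a finite product of groups $\SL_n(F)$ over $p$-adic fields. We prove that the length of any smooth mod~$p$ representation of~$G$ is at most the dimension of its invariants under a small compact open subgroup of a maximal torus, which does not depend on the representation. When this dimension is finite, the invariants generate. This makes the finite length theorem of Dotto--Le--Le~Hung--Morra effective, and extends it to products of groups $\GL_2(F)$.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $p$ is a prime, $\bF$ is a finite extension of~$\bF_p$, and $F$ is an extension of~$\bQ_p$ of degree~$d$, with ring of integers~$\cO$ and uniformizer~$\varpi$. An admissible smooth $\bF$-representation of $\GL_2(F)$ can have infinite length, even if it has a central character. For the Hecke eigenspaces that occur in the mod~$p$ Langlands program, finite length was proved in \cite{BHHMS2,BHHMSFL,Ber} for unramified~$F$, under genericity hypotheses. Timmins \cite{Tim} proved it for admissible representations of minimal positive GK-dimension.

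Dotto, Le, Le~Hung and Morra \cite{DLLM} treat arbitrary~$F$ when $p>2$. They show that a representation~$\pi$ satisfying Sorgdrager's Casimir condition \cite{Sor} has finite length if and only if it is finitely generated, if and only if it is $Z$-finite. Their input is Zhao's theorem \cite{Zhao} that $\pi^\vee$, if infinite-dimensional, is finite and faithful over the Iwasawa algebra of a ramified torus. Their argument bounds the number of infinite-dimensional constituents of~$\pi$ by the rank of~$\pi^\vee$ over this algebra. It does not bound the length, or produce generators.

We show that the vectors fixed by the torus do both, and that the resulting inequality needs no hypothesis on~$\pi$ or on~$p$. The notation is as follows:
\begin{enumerate}
\item $G:=\prod_{i=1}^r\SL_{n_i}(F_i)$, where $n_i\ge2$ and $F_i/\bQ_p$ is finite.
\item $S:=\prod_i S_i$, where $S_i\subset\SL_{n_i}(F_i)$ is a closed subgroup isomorphic to $\bZ_p^{(n_i-1)[F_i:\bQ_p]}$. For instance, $S_i$ can be any torsion-free compact open subgroup of a maximal torus.
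\item $T:=S^p$ is the subgroup of $p$-th powers.
\end{enumerate}

\begin{thm}\label{thm:main}
Every smooth $\bF[G]$-module $\pi$ satisfies
\[\len_{\bF[G]}\pi\ \le\ \dim_\bF\pi^T.\]
If the right-hand side is finite, then:
\begin{enumerate}
\item every $S$-fixed vector in a quotient of~$\pi$ lifts to a $T$-fixed vector of~$\pi$;
\item every subrepresentation of~$\pi$ is generated by its $T$-fixed vectors.
\end{enumerate}
\end{thm}

To compare with \cite{DLLM}, let $p>2$ and $\Pi:=\left(\begin{smallmatrix}0&1\\ \varpi&0\end{smallmatrix}\right)$. Zhao's torus is $T_F:=\exp(p^2\cO\Pi)$, the group of $p$-th powers in $\exp(p\cO\Pi)\cong\bZ_p^d$. It lies in a uniform open subgroup $H_F\subset\SL_2(F)$ defined in \cite{Zhao}. The algebra $\bF[\![H_F]\!]$ has a filtration whose graded ring~$B_F$ is a polynomial ring containing the Casimir ideal~$J_F$ (see~\S\ref{sec:casimir}).

\begin{defn}
Let $\cD(F_1,\dots,F_r)$ be the category of smooth $\bF$-representations $\pi$ of $\prod_i\GL_2(F_i)$ such that $\pi^\vee$ is finite over $\bF[\![\prod_iH_{F_i}]\!]$ and, for a good filtration, the $\bigotimes_iB_{F_i}$-module $\gr\pi^\vee$ is killed by a power of each~$J_{F_i}$. Thus $\cD(F)$ is the category~$\cD$ of \cite{DLLM}.
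\end{defn}

\begin{cor}\label{cor:casimir}
Let $p>2$, $\pi\in\cD(F_1,\dots,F_r)$ and $T=\prod_iT_{F_i}$. Then $\pi^T$ is finite-dimensional. As a representation of $\prod_i\SL_2(F_i)$, the module $\pi$ is generated by~$\pi^T$ and has length at most $\dim_\bF\pi^T$.
\end{cor}

In particular, the three equivalent conditions of \cite{DLLM} always hold. The corollary applies to the Hecke eigenspaces on definite quaternion algebras and Shimura curves considered there, which lie in~$\cD(F)$ by \cite[Pf.~of Thm.~5.3.1]{SorThesis}. They are therefore generated by their $T_F$-fixed vectors.

For $r=1$ we also give bounds whose constants do not involve~$p$. Let $E:=F(\Pi)$, and let $S_E$ be the group of principal units of~$E$ of norm one. We choose $\varpi$ so that $S_E$ is torsion-free. This is possible, and does not affect~$\cD(F)$ (see~\S\ref{sec:casimir}). Put
\[\mu(\pi):=\tfrac12\rk_{\bF[\![S_E]\!]}\pi^\vee .\]

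\begin{thm}\label{thm:mu}
Let $p>2$ and $\pi\in\cD(F)$.
\begin{enumerate}
\item The number $\mu(\pi)$ is an integer, and at most $\mu(\pi)$ of the Jordan--H\"older factors of the $\GL_2(F)$-representation~$\pi$ are infinite-dimensional.
\item Writing $\pi_{\SL_2(F)}$ for the coinvariants, we have
\[\len_{\bF[\GL_2(F)]}\pi\le(2^d+1)\,\mu(\pi)+\dim_\bF\pi_{\SL_2(F)}.\]
\end{enumerate}
\end{thm}

Part~(1) is optimal: $S_E$ acts freely on $\mathbb P^1(F)$ with two orbits, so principal series have $\mu=1$. Since $[S_E:T_F]=p^{2d}$, the rank used in \cite{DLLM} is $2p^{2d}\mu(\pi)$.

\begin{rmk}
One cannot replace $T$ by~$S$ in Thm.~\ref{thm:main}(1). Indeed, the map on $S_E$-invariants from $C^\infty(\mathbb P^1(F),\bF)$ to the Steinberg representation has cokernel $H^1(S_E,\bF)\neq0$. See \cite{CW} for other results on the restriction of mod~$p$ representations to tori.
\end{rmk}

\begin{rmk}
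For $\SL_n(F)$, finiteness of $\dim\pi^T$ forces the GK-dimension to be at most $(n-1)d$. An example is $C^\infty(\mathbb P^{n-1}(F),\bF)$, with $S$ in an elliptic torus. So for $n\ge3$ we do not reach the GK-dimension expected of Hecke eigenspaces. We also do not verify the Casimir condition for Hecke eigenspaces at several places at once, and we do not claim that $2^d+1$ is the best constant.
\end{rmk}

\section{Proof of Thm.~\ref{thm:main}}\label{sec:main}

Until the last proof of this section we take $G=\SL_n(F)$. Put $\delta:=(n-1)d$ and $K_m:=G\cap(1+p^mM_n(\cO))$. Write $\Lambda_S:=\bF[\![S]\!]=\bF[\![x_1,\dots,x_\delta]\!]$, where the $1+x_i$ form a basis of~$S$, and let $\fm$ be its maximal ideal. We call a smooth $\bF[G]$-module~$\pi$ \emph{$S$-admissible} if $\pi^\vee$ is finite over~$\Lambda_S$. By Nakayama's lemma, this is equivalent to $\dim\pi^{S'}<\infty$ for one, or every, open subgroup $S'\subset S$. It is inherited by subquotients.

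The main point is that $G$ acts on the local cohomology $H^i_\fm(\pi^\vee)$, and acts trivially for $i<\delta$. The action is a form of the one on Kohlhaase's higher smooth duals \cite{Koh}. Its triviality will follow from the next proposition, which is proved in~\S\ref{sec:growth} and takes the place of Zhao's faithfulness theorem.

\begin{prop}\label{prop:growth}
Let $\pi$ be a smooth $\bF[G]$-module with $\dim\pi^{K_m}=O(p^{m(\delta-1)})$. Then $G$ acts trivially on~$\pi$.
\end{prop}

Group cohomology below is continuous cohomology, and direct limits are taken along restriction maps.

\begin{lemma}\label{lem:compare}
Let $\pi$ be $S$-admissible and $M:=\pi^\vee$. There are $S$-equivariant isomorphisms
\[\varinjlim_U H^i(U,M)\cong H^i_\fm(M),\]
where $U$ runs over the compact open subgroups of~$G$.
\end{lemma}

\begin{proof}
Let $L:=\mathfrak{sl}_n(\cO)$ and $L_0:=L\cap\operatorname{Lie}S$, and write $L=L_0\oplus L_1$ as $\bZ_p$-modules. Fix $a\ge2$ such that $S_a:=\exp(p^aL_0)$ lies in~$S$. For $m\ge a$, the lattice $\mathfrak u_m:=p^aL_0\oplus p^mL_1$ satisfies $[\mathfrak u_m,\mathfrak u_m]\subset p^2\mathfrak u_m$, because $L_0$ is abelian. Hence $U_m:=\exp\mathfrak u_m$ is a uniform group \cite[Thm.~9.8]{DDMS}. We claim that restriction gives an isomorphism
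\begin{equation}\label{eq:res}
\varinjlim_m H^i(U_m,M)\xrightarrow{\ \sim\ }H^i(S_a,M).
\end{equation}

Let $\fn$ and $\fn_m$ be the augmentation ideals of $\bF[\![S_a]\!]$ and $\bF[\![U_m]\!]$. The submodule $\fn^2M$ is open in~$M$. So for all large~$m$, which we now assume, we have $(g-1)M\subset\fn^2M$ for $g\in\exp(p^mL_1)$. The $\fn_m$-adic graded ring of $\bF[\![U_m]\!]$ is the symmetric algebra on $\mathfrak u_m\otimes\bF$ \cite[Thm.~7.24]{DDMS}. The variables coming from~$L_1$ kill the degree zero part of $\gr_{\fn_m}M$, hence by commutativity all of it. Thus $\fn_m^jM=\fn^jM+\fn_m^{j+1}M$ for all~$j$. Since $\fn^jM$ is open, this gives $\fn_m^jM=\fn^jM$.

This filtration of~$M$ yields a spectral sequence with $E_1$-page
\[H^*(U_m,\bF)\otimes\gr_\fn M=\textstyle\bigwedge^*\Hom(\mathfrak u_m,\bF)\otimes\gr_\fn M,\]
by Lazard's computation of the cohomology of uniform groups \cite[V.2.2]{Laz}. The differential $d_1$ is the cup product with the cocycle $g\mapsto(g-1\colon\gr^j_\fn M\to\gr^{j+1}_\fn M)$. So $(E_1,d_1)$ is the tensor product of the Koszul complex of $\gr_\fn M$ over $\gr_\fn\bF[\![S_a]\!]$ with $\bigwedge^*\Hom(p^mL_1,\bF)$, the latter having zero differential.

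The Koszul cohomology is finite-dimensional, since $\gr_\fn M$ is finitely generated. Hence $E_2$ is concentrated in filtration degrees $0\le j\le j_0$, with $j_0$ independent of~$m$. The filtration on cochains is complete, so the spectral sequence converges to $H^*(U_m,M)$, and $E_\infty=E_{j_0+2}$. The same holds for~$S_a$ in place of~$U_m$. Because these bounds are uniform, we may pass to the direct limit over~$m$. On $E_1$-pages, restriction to~$S_a$ becomes an isomorphism in the limit, as the transition maps kill $\Hom(p^mL_1,\bF)$. This proves~\eqref{eq:res}.

As $a$ and $m$ vary, the groups $U_m$ are cofinal among open subgroups of~$G$. Finally,
\[\varinjlim_aH^i(S_a,M)=\varinjlim_a\Ext^i_{\Lambda_S}(\bF[S/S_a],M)=H^i_\fm(M).\]
All these maps commute with the action of~$S$.
\end{proof}

We say that a finite $\bF[\![x_1,\dots,x_\delta]\!]$-module $M$ satisfies (QB) if $\fm H^i_\fm(M)=0$ for all $i<\delta$. For modules of positive rank this is the quasi-Buchsbaum condition.

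\begin{lemma}\label{lem:QB}
Let $\pi$ be $S$-admissible and $M:=\pi^\vee$.
\begin{enumerate}
\item If $M$ is $\Lambda_S$-torsion, then $G$ acts trivially on~$\pi$, and $\pi$ is finite-dimensional.
\item The module $M$ satisfies \emph{(QB)}, and $H^0_\fm(M)=M^G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) There is an $a$ such that $S^{p^{a+m}}\subset K_m$ for all~$m$. Hence
\[\dim\pi^{K_m}\le\dim M/\fm^{\delta p^{a+m}}M=O(p^{m(\delta-1)}).\]
By Prop.~\ref{prop:growth} the action is trivial, so $\pi=\pi^S$ is finite-dimensional.

(2) The group $G$ acts on $\sigma_i:=\varinjlim_UH^i(U,M)$ by conjugation. The action is smooth, since $U$ acts trivially on $H^i(U,M)$. By Lem.~\ref{lem:compare} and local duality, $\sigma_i^\vee\cong\Ext^{\delta-i}_{\Lambda_S}(M,\Lambda_S)$, up to inversion on~$S$. For $i<\delta$ this is a finite torsion $\Lambda_S$-module, so $G$ acts trivially on~$\sigma_i$ by~(1). This gives (QB). For $i=0$ it gives $H^0_\fm(M)=\bigcup_UM^U=M^G$.
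\end{proof}

The next two lemmas concern finite modules over $\bF[\![x_1,\dots,x_\delta]\!]$, for any $\delta\ge1$. Cutting by squares of parameters is a standard device in the theory of quasi-Buchsbaum modules \cite{SV,Suz}; we prove what we need.

\begin{lemma}\label{lem:cut}
Suppose that $M$ satisfies \emph{(QB)}.
\begin{enumerate}
\item The torsion submodule of~$M$ is $H^0_\fm(M)$. In particular, it is killed by~$\fm$.
\item If $\delta\ge2$, then $M/x_1^2M$ satisfies \emph{(QB)} and has rank $2\rk M$ over $\bF[\![x_2,\dots,x_\delta]\!]$. Moreover, $H^1_\fm(M)\to H^1_\fm(M/x_1^2M)$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
By local duality, the modules $\Ext^j(M,\bF[\![x_1,\dots,x_\delta]\!])$ have finite length for $j\ge1$. So $M$ is free at every non-maximal prime. This gives~(1), and the rank in~(2) follows by localizing at~$(x_1)$.

For $y\in\{x_1,x_1^2\}$, let $C(y)$ be the complex $M\xrightarrow{y}M$ in degrees $-1,0$. Its cohomology in degree~$-1$ has finite length, so $H^i_\fm(C(y))=H^i_\fm(M/yM)$ for $i\ge0$. For $i<\delta$, the element $y$ kills $H^i_\fm(M)$, which therefore injects into $H^i_\fm(M/yM)$. For $0\le i<\delta-1$ we obtain exact sequences
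\[0\to H^i_\fm(M)\to H^i_\fm(M/yM)\to H^{i+1}_\fm(M)\to0.\]
Consider the map $C(x_1)\to C(x_1^2)$ given by $1$ in degree~$-1$ and by $x_1$ in degree~$0$. It induces zero on the left-hand terms and the identity on the right-hand terms. It therefore splits the sequence for $y=x_1^2$, and $\fm$ kills $H^i_\fm(M/x_1^2M)$. This local cohomology is unchanged when computed over $\bF[\![x_2,\dots,x_\delta]\!]$.
\end{proof}

\begin{lemma}\label{lem:AR}
Let $I_j:=(x_1^2,\dots,x_j^2)$.
\begin{enumerate}
\item If $M'\subset M$ and $M/M'$ satisfies \emph{(QB)}, then $M'\cap I_\delta M\subset\fm M'$.
\item If $M$ satisfies \emph{(QB)}, then $\dim_\bF H^1_\fm(M)[\fm]\le2^{\delta-1}\rk M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We show by induction that $M'\cap I_jM\subset\fm M'$, the case $j=0$ being trivial. Let $u=x_j^2v+u_1\in M'$, with $v\in M$ and $u_1\in I_{j-1}M$. By Lem.~\ref{lem:cut}(2), the module $M/(M'+I_{j-1}M)$ satisfies (QB) over $\bF[\![x_j,\dots,x_\delta]\!]$. The image of~$v$ in it is killed by~$x_j^2$, hence by~$x_j$, by Lem.~\ref{lem:cut}(1). So $x_jv=u'+u_2$, with $u'\in M'$ and $u_2\in I_{j-1}M$. Then
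\[u-x_ju'=x_ju_2+u_1\in M'\cap I_{j-1}M\subset\fm M',\]
and so $u\in\fm M'$.

(2) By Lem.~\ref{lem:cut}(2), $H^1_\fm(M)$ embeds in $H^1_\fm(M/I_{\delta-1}M)$. The module $M/I_{\delta-1}M$ has rank $2^{\delta-1}\rk M$ over $\bF[\![x_\delta]\!]$. Its first local cohomology is thus a sum of that many copies of $\bF(\!(x_\delta)\!)/\bF[\![x_\delta]\!]$, and each copy has one-dimensional socle.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:main}]
We may assume that $\dim\pi^T<\infty$. We prove~(1) by induction on the number~$r$ of factors. Let $\pi\to\bar\pi$ be a surjection and $\bar v\in\bar\pi^S$.

Suppose that $r=1$, and put $M:=\pi^\vee$ and $M':=\bar\pi^\vee\subset M$. The quotient $M/M'$ is dual to a subrepresentation of~$\pi$, so it satisfies (QB) by Lem.~\ref{lem:QB}. The vector $\bar v$ is a linear form on $M'/\fm M'$. By Lem.~\ref{lem:AR}(1), it extends to a linear form on $M/I_\delta M$. As $p\ge2$, the ideal $I_\delta$ contains the elements $x_i^p$, which generate the augmentation ideal of~$T$. The extension is therefore a $T$-fixed lift of~$\bar v$.

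For $r>1$, write $G=G_1\times G'$, and similarly for $S$ and~$T$. Some open subgroup $S''\subset S'$ fixes a lift of~$\bar v$. The $G_1$-representation $\pi^{S''}$ is $S_1$-admissible, and its image in~$\bar\pi$ contains~$\bar v$. By the case $r=1$, the vector $\bar v$ lies in the image of~$\pi^{T_1}$. Now $\pi^{T_1}$ is a $G'$-representation with finite-dimensional $T'$-invariants. By induction, $\bar v$ lifts to $(\pi^{T_1})^{T'}=\pi^T$. This proves~(1).

Let $\pi_1\subsetneq\pi_2\subset\pi$ be subrepresentations. Since $S$ is pro-$p$, we have $(\pi_2/\pi_1)^S\neq0$. Applying~(1) to~$\pi_2$ gives $\pi_1^T\subsetneq\pi_2^T$, and the bound on the length follows. So does~(2), because $\pi_2$ and the subrepresentation generated by~$\pi_2^T$ have the same $T$-invariants.
\end{proof}

\section{Proofs of Cor.~\ref{cor:casimir} and Thm.~\ref{thm:mu}}\label{sec:casimir}

Let $p>2$, and let $e$ be the ramification index of~$F$. As in \cite{Zhao}, we assume that $\bF$ contains the quadratic extension of the residue field~$k_F$. We recall the following from \cite[\S\S1--2]{Zhao}.

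The ring $B_F$ is polynomial in variables $\mathsf e_{\tau,j},\mathsf f_{\tau,j},\mathsf h_{\tau,j}$, for $\tau\colon k_F\to\bF$ and $0\le j<e$. For $u\in\cO^\times$, the symbol of $\exp(p^2u\varpi^jY)-1$ is $\sum_\tau\tau(u)\mathsf e_{\tau,j}$, $\sum_\tau\tau(u)\mathsf f_{\tau,j}$ or $\sum_\tau\tau(u)\mathsf h_{\tau,j}$, according as $Y$ is
$\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$,
$\left(\begin{smallmatrix}0&0\\\varpi&0\end{smallmatrix}\right)$ or
$\left(\begin{smallmatrix}\varpi&0\\0&-\varpi\end{smallmatrix}\right)$.
Put $\mathsf e_\tau(X):=\sum_j\mathsf e_{\tau,j}X^{e-1-j}$, and define $\mathsf f_\tau(X),\mathsf h_\tau(X)$ similarly. Then $J_F$ is generated by the coefficients of the polynomials
\begin{equation}\label{eq:casimir}
\mathsf h_\tau(X)^2+4X\,\mathsf e_\tau(X)\,\mathsf f_\tau(X).
\end{equation}
(We have dropped the nonzero constants $\mu_{k,j}$ of \emph{loc.\ cit.}, which do not depend on~$j$ because the minimal polynomial of~$\varpi$ is Eisenstein.) The graded ring of $\bF[\![T_F]\!]$ is $A_F:=\bF[\mathsf e_{\tau,j}+\mathsf f_{\tau,j}]$.

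The group $H_F$ and the filtration do not depend on~$\varpi$. Replacing $\varpi$ by~$u\varpi$ changes \eqref{eq:casimir} by the substitution $X\mapsto X/\tau(u)$ and the factor $\tau(u)^{2e}$, so $\cD(F)$ does not depend on~$\varpi$ either. If $S_E$ has torsion, then $E=F(\zeta_p)$. Since $F$ has two ramified quadratic extensions, we can choose $\varpi$ to avoid this.

\begin{proof}[Proof of Cor.~\ref{cor:casimir}]
As observed in \cite{Zhao}, $B_F/J_F$ is finite over~$A_F$. Indeed, over a field, the equation $\mathsf h_\tau(X)^2=4X\mathsf e_\tau(X)^2$ forces both sides to vanish, by parity of degrees, so the graded Nakayama lemma applies. Hence $\gr\pi^\vee$ is finite over $\bigotimes_iA_{F_i}$. By completeness, $\pi^\vee$ is finite over $\bF[\![T]\!]$. Now apply Thm.~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:mu}]
We use the results of~\S\ref{sec:main} with $S=S_E$. The category $\cD(F)$ is closed under subquotients \cite[\S2]{DLLM}, its objects have finite length by Cor.~\ref{cor:casimir}, and $\mu$ is additive. Put $M:=\pi^\vee$.

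(1) By Lem.~\ref{lem:QB}(1), $\mu$ is positive on infinite-dimensional objects. It therefore suffices to prove that $\mu(\pi)\in\bZ$. After enlarging~$\bF$, we may assume that $\pi$ is absolutely irreducible, and that a scalar multiple~$\iota$ of~$\Pi$ acts on~$M$ as an involution. Its eigenspaces $M^\pm$ are stable under~$S_E$, and we will show that they have the same rank.

Conjugation by~$\Pi$ preserves $H_F$ and the filtration. On $B_F$ it exchanges $\mathsf e_{\tau,j}$ with $\mathsf f_{\tau,j}$, and negates $\mathsf h_{\tau,j}$. Give $M$ the good filtration $(\mathrm{Fil}^\bullet\bF[\![H_F]\!])M$, which is stable under~$\iota$. By \cite[Lem.~2.2]{Zhao}, some power $J_F^N$ kills $\gr M$.

By \eqref{eq:casimir}, the anti-invariant elements $\mathsf e_{\tau,j}-\mathsf f_{\tau,j}$ and $\mathsf h_{\tau,j}$ have no common zero on $V(J_F)$ except the origin. So they generate the unit ideal in $(B_F/J_F^N)\otimes_{A_F}\Frac(A_F)$, a finite-dimensional algebra over an infinite field. Some $\Frac(A_F)$-linear combination of them is therefore a unit. This unit exchanges the two eigenspaces of~$\iota$ on $\gr M\otimes_{A_F}\Frac(A_F)$. Hence $\gr M^+$ and $\gr M^-$ have the same rank over~$A_F$. It follows that $M^+$ and $M^-$ have the same rank over $\bF[\![T_F]\!]$, and so over $\bF[\![S_E]\!]$.

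(2) By Lem.~\ref{lem:QB}(2) and Lem.~\ref{lem:cut}(1), the torsion submodule of the dual of any object of~$\cD(F)$ consists of its $\SL_2(F)$-invariants. In particular it is stable under $\GL_2(F)$. The torsion submodule $M_0$ of~$M$ has dimension $\dim\pi_{\SL_2(F)}$.

Choose a longest chain $M_0\subset M_1\subset\dots\subset M_l=M$ of closed $\GL_2(F)$-submodules whose successive quotients are nonzero and torsion-free. Let $P$ be one of these quotients, and let $P'\subset P$ be a minimal nonzero closed $\GL_2(F)$-submodule. Then $P/P'$ is torsion, since otherwise the saturation of~$P'$ would lengthen the chain. So $P/P'$ is killed by~$\fm$. As $H^0_\fm(P)=0$, it embeds in $H^1_\fm(P')[\fm]$. By Lem.~\ref{lem:AR}(2) and part~(1),
\[\len P^\vee\le1+2^{d-1}\rk P=1+2^d\mu(P^\vee)\le(2^d+1)\,\mu(P^\vee).\]
Summing over the chain gives the result.
\end{proof}

\section{Proof of Prop.~\ref{prop:growth}}\label{sec:growth}

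We need a quantitative form of the faithfulness of unipotent Iwasawa algebras proved in \cite{HMS}. We obtain it by interpolation on a product of Lubin--Tate discs. The product map that we use is the one studied in \cite{Far} and \cite{BHHMS3}. Interpolation with a logarithmic loss appears, for the multiplicative group, in \cite{Ars}.

Let $q=p^f$ be the order of~$k_F$, so that $d=ef$, and let $\val$ be the $\varpi$-adic valuation. Let $k$ be an algebraic closure of~$\bF$, and fix $k_F\subset k$. The letter $C$ will denote an algebraically closed extension of~$k$, complete for a nontrivial real valuation~$w$, with valuation ring $\cO_C$ and maximal ideal~$\fm_C$. Put
\[\cX(C):=\Hom_{\bQ_p}(F,1+\fm_C).\]
This is an $F$-vector space, written additively, with $(a\chi)(u)=\chi(au)$. A $\bZ_p$-basis $u_1,\dots,u_d$ of~$\cO$ gives coordinates $X_i(\chi):=\chi(u_i)-1$, which identify $\cX(C)$ with~$\fm_C^d$. In this way we evaluate elements of $\bF[\![\cO]\!]=\bF[\![X_1,\dots,X_d]\!]$ on~$\cX(C)$. Put $w(\chi):=\min_iw(X_i(\chi))$.

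Let $a*x$ denote the action of $a\in\cO$ on $x\in\fm_C$ through the Lubin--Tate group with logarithm $\sum_{m\ge0}\varpi^{-m}x^{q^m}$. Then $\varpi*x=x^q$, and
\begin{equation}\label{eq:LT}
w(a*x-a'*x)=q^{\val(a-a')}w(x).
\end{equation}

By a \emph{series} we mean a formal sum $\sum_\alpha c_\alpha x^\alpha$ in finitely many variables, with exponents in $\bZ[1/p]_{\ge0}$, which has finitely many terms of total degree below any given bound. Its order, denoted $\ord$, is the least total degree of a nonzero term. For $R\ge1$, let $Q(R)$ be the largest power of~$q$ not exceeding $(qR)^d$.

\begin{lemma}\label{lem:param}
There are series $\Phi_1,\dots,\Phi_d$ in $x_1,\dots,x_d$, with coefficients in~$k$, with the following properties.
\begin{enumerate}
\item For every~$C$, the map $\Phi\colon\fm_C^d\to\cX(C)$ with coordinates~$\Phi_i$ is surjective, and $\Phi(x)=0$ if some $x_j$ is zero.
\item $\Phi(a_1*x_1,\dots,a_d*x_d)=a_1\cdots a_d\,\Phi(x)$ for all $a_j\in\cO$.
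\item We have $\ord\Phi_i\ge1$, and the terms of~$\Phi_i$ of degree at most~$R$ have exponents in $Q(R)^{-1}\bZ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bB$ be the Fargues--Fontaine ring attached to $C$ and~$\bQ_p$, with Frobenius~$\varphi$. Let $F_0\subset F$ be the maximal unramified subfield, and put $\bB_F:=\bB\otimes_{F_0}F$ and $\varphi_F:=\varphi^f\otimes1$. We use the following results from \cite[\S4.4 and Thm.~6.2.1]{FF}.
\begin{itemize}
\item The map $z\mapsto\log[z]$ is a continuous isomorphism $1+\fm_C\to\bB^{\varphi=p}$. It sends the Artin--Hasse exponential $\AH(y)$ to $\sum_{m\in\bZ}p^m[y^{p^{-m}}]$.
\item The map $\cL(x):=\sum_{m\in\bZ}\varpi^m[x^{q^{-m}}]$ is a bijection $\fm_C\to\bB_F^{\varphi_F=\varpi}$, and $\cL(a*x)=a\cL(x)$.
\item Every element of $\bB_F^{\varphi_F=\varpi^d}$ is a product of $d$ elements of $\bB_F^{\varphi_F=\varpi}$.
\end{itemize}
Write $\varpi^d=\varepsilon q$, and choose a unit $\eta$ of $W(k)\otimes_{W(k_F)}\cO$ with $\varphi_F(\eta)=\varepsilon^{-1}\eta$. Multiplication by~$\eta$ identifies $\bB_F^{\varphi_F=\varpi^d}$ with $\bB_F^{\varphi_F=q}$. By Galois descent, the latter is $\bB^{\varphi=p}\otimes_{\bQ_p}F$, and on it
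\[\Tr:=1\otimes\Tr_{F/\bQ_p}=\sum_{i=0}^{f-1}(\varphi/p)^i\circ\Tr_{F/F_0}.\]
Define $\Phi(x)\in\cX(C)$ by
\[\log[\Phi(x)(u)]=\Tr\bigl(u\eta\,\cL(x_1)\cdots\cL(x_d)\bigr).\]
Properties (1) and~(2) follow, since the trace form of~$F$ is nondegenerate.

It remains to expand this formula. For $\nu\in\bZ^d$, put $\Sigma\nu:=\sum_j\nu_j$ and $y_\nu:=\prod_jx_j^{q^{-\nu_j}}$. Then $\prod_j\cL(x_j)=\sum_\nu\varpi^{\Sigma\nu}[y_\nu]$. We group the terms into cosets of $\bZ(1,\dots,1)$, and use $\eta\varpi^{md}=q^m\varphi_F^{-m}(\eta)$. For $u\in\cO$ this gives
\[\log[\Phi(x)(u)]=\sum_{0\le\Sigma\nu<d}\ \sum_{m\in\bZ}p^m\varphi^{-m}(c_{u,\nu}[y_\nu]),\qquad c_{u,\nu}:=\Tr_{F/F_0}(u\eta\varpi^{\Sigma\nu})\in W(k).\]
Writing $c_{u,\nu}=\sum_{l\ge0}p^l[c_{u,\nu,l}]$, we find
\[\Phi(x)(u)=\prod_{0\le\Sigma\nu<d}\ \prod_{l\ge0}\AH(c_{u,\nu,l}\,y_\nu)^{p^l}.\]
For each $\nu$ in this product some $\nu_j$ is at most~$0$, so $y_\nu$ has degree at least~$1$. If $y_\nu$ has degree at most~$R$, then $q^{-\nu_j}\le R$ for all~$j$, and hence $q^{\nu_j}\le q^dR^{d-1}$ for all~$j$. So there are finitely many such~$\nu$, and the exponents of $y_\nu$ lie in $Q(R)^{-1}\bZ$. Thus $\Phi_i:=\Phi(x)(u_i)-1$ is a series independent of~$C$ which satisfies~(3).
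\end{proof}

Put $s:=n-1$. The ring $\bF[\![\cO^s]\!]$ is a power series ring in $\delta=sd$ variables, and its elements can be evaluated on~$\cX(C)^s$.

\begin{lemma}\label{lem:interp}
Let $c\ge1$ be an integer. There is a $\kappa>0$, depending only on $F,s,c$, with the following property. Let $R\ge2$, let $\chi_1,\dots,\chi_s\in\cX(C)$ with $w(\chi_1)=1$, and suppose that $g\in\bF[\![\cO^s]\!]$ satisfies
\begin{equation}\label{eq:small}
w\bigl(g(\chi_1+a_1\chi_1,\dots,\chi_s+a_s\chi_1)\bigr)\ge R\qquad\text{for all }a_1,\dots,a_s\in p^c\cO.
\end{equation}
Then $\ord g\ge\kappa R/\log R$.
\end{lemma}

\begin{proof}
Write $\chi_1=\Phi(\xi_1,\dots,\xi_d)$. By Lem.~\ref{lem:param}(2), we may replace $\xi_j$ by $\xi_j^{q^{\nu_j}}$ whenever $\Sigma\nu=0$. Choosing $\nu$ to minimize $\sum_jw(\xi_j)$, we arrange that $\max_jw(\xi_j)\le q\min_jw(\xi_j)$. Since $\ord\Phi_i\ge1$, we have $\min_jw(\xi_j)\le1$. After multiplying $w$ by a constant at least~$1$, which preserves~\eqref{eq:small}, we may assume that $1\le w(\xi_j)\le q$ for all~$j$.

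Take $s$ tuples of variables $x_h=(x_{h,1},\dots,x_{h,d})$, and consider
\[\tilde g(x):=g\bigl(\chi_1-\chi_1+\Phi(x_1),\ \dots,\ \chi_s-\chi_1+\Phi(x_s)\bigr).\]
This is a series with coefficients in~$\cO_C$. Its reduction modulo~$\fm_C$ is $g\circ\Phi:=g(\Phi(x_1),\dots,\Phi(x_s))$. Let $P$ be the sum of the terms of~$\tilde g$ of degree at most~$R$, and let $Q:=Q(R)$. By Lem.~\ref{lem:param}(3), $P$ is a polynomial in the variables $z_{h,j}:=x_{h,j}^{1/Q}$.

Let $b\ge0$ be the largest integer such that
\begin{equation}\label{eq:b}
\delta\,b\,q^{b+ec+1}<QR.
\end{equation}
Let $Z_j$ consist of the $q^b$ elements $(\gamma*\xi_j)^{1/Q}$, where $\gamma$ runs over representatives for $1+p^c\cO$ modulo $p^c\varpi^b$. By Lem.~\ref{lem:param}(2) and~\eqref{eq:small}, we have $w(\tilde g)\ge R$ on the grid where $z_{h,j}\in Z_j$ for all $h,j$. On this grid $w(x_{h,j})\ge1$, so we also have $w(P)\ge R$. For $z\in Z_j$, formula~\eqref{eq:LT} gives
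\[\sum_{z'\in Z_j\smallsetminus\{z\}}w(z-z')\le\frac qQ\sum_{i=0}^{b-1}q^{b-i}q^{ec+i}=\frac{b\,q^{b+ec+1}}{Q}<\frac R\delta.\]
Hence the Lagrange interpolation polynomial of~$P$ on the grid has coefficients in~$\fm_C$. This polynomial is the remainder of~$P$ upon division by the monic polynomials $\prod_{z\in Z_j}(z_{h,j}-z)$. So the reduction of~$P$ modulo~$\fm_C$ lies in the ideal generated by the~$z_{h,j}^{q^b}$, and
\[\ord(g\circ\Phi)\ge\min(R,\,q^b/Q).\]
By~\eqref{eq:b} we have $b+1=O(\log R)$. By maximality of~$b$, we have $q^b/Q\ge R/(\delta(b+1)q^{ec+2})$. Therefore $\ord(g\circ\Phi)\ge\kappa'R/\log R$, where $\kappa'>0$ depends only on $F,s,c$.

Finally, let $C_0$ be a completed algebraic closure of $\Frac k[\![\cO^s]\!]$ for the valuation $w_0=\ord$, and let $\theta\in\cX(C_0)^s$ be the tautological point. By Lem.~\ref{lem:param}(1), we can write $\theta_h=\Phi(\xi^0_h)$. The number $\rho:=\min_{h,j}w_0(\xi^0_{h,j})$ is positive and depends only on $F$ and~$s$. Then
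\[\ord g=w_0\bigl((g\circ\Phi)(\xi^0)\bigr)\ge\rho\,\ord(g\circ\Phi),\]
so we can take $\kappa=\rho\kappa'$.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop:growth}]
Suppose that $G$ acts nontrivially. Let $N\cong F^s$ be the unipotent radical of the standard parabolic subgroup of type $(s,1)$, and let $N_0:=\cO^s\subset N$. The element $t:=\operatorname{diag}(p,\dots,p,p^{-s})$ is central in the Levi subgroup, and acts on~$N$ by~$p^n$. The conjugates of~$N$ generate~$G$, so $N$ acts nontrivially on~$\pi$. Conjugating by~$t$, we find a vector $v\in\pi$ that is not fixed by~$N_0$. Choose $a\ge1$ such that $K_a$ fixes~$v$.

For $m\ge1$, let $I\subset\bF[\![N_0]\!]$ be the annihilator of $t^mv$, and let $\fa$ be the maximal ideal of $\bF[\![N_0]\!]$. The vector $t^mv$ is fixed by $K_{a+nm}$, which is normalized by~$N_0$. Hence $I$ is $\fa$-primary, and
\begin{equation}\label{eq:colength}
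\dim\pi^{K_{a+nm}}\ge\dim\bF[\![N_0]\!]/I.
\end{equation}
The vector $t^mv$ is also fixed by the intersection of~$K_a$ with the Levi subgroup. The Levi subgroup acts on~$N$ through the isogeny $A\mapsto\det(A)A$ of~$\GL_s$. So $I$ is stable under $1+p^cM_s(\cO)$, for some $c\ge1$ independent of~$m$. Lastly, $t^mv$ is not fixed by $p^{nm}N_0$, so $\fa^{p^{nm}}\not\subset I$.

Put $R:=\lfloor p^{nm}/\delta\rfloor$, and take $m$ large enough that $R\ge2$. In a regular local ring of dimension~$\delta$, the integral closure of~$I^\delta$ is contained in~$I$, by the Brian\c con--Skoda theorem of Lipman--Sathaye \cite[\S13.3]{HS}. Therefore $\fa^R$ is not contained in the integral closure of~$I$. By the valuative criterion \cite[\S6.8]{HS}, there is a discrete valuation~$w$ on $\Frac\bF[\![N_0]\!]$, nonnegative on $\bF[\![N_0]\!]$, with $w(I)>R\,w(\fa)$. As $I$ contains a power of~$\fa$, we have $w(\fa)>0$. We normalize $w(\fa)=1$.

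Let $C$ be a completed algebraic closure of this valued field, and let $(\chi_1,\dots,\chi_s)\in\cX(C)^s$ be the tautological point. After permuting the coordinates, we may assume that $w(\chi_1)=1$. Since $I$ is stable under $1+p^cM_s(\cO)$, every $g\in I$ satisfies~\eqref{eq:small}. By Lem.~\ref{lem:interp}, we have $I\subset\fa^{\lceil\kappa R/\log R\rceil}$. It now follows from~\eqref{eq:colength} that
\[\dim\pi^{K_{a+nm}}\ge\kappa''\,(p^{nm}/m)^\delta\]
for some $\kappa''>0$ and all large~$m$. This contradicts the hypothesis.
\end{proof}

\end{document}
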